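\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{nb}{Note}
\newtheorem*{keywords}{Key Words}
\newtheorem*{subjclass}{2020 AMS Classification}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tiy}{O(R^{-\infty})}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Per}{Per}
\title{\bfseries De Giorgi-type rigidity for convolution models of phase transitions via threshold dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Giorgi's conjecture asserts that monotone entire solutions of the Allen--Cahn equation are planar up to dimension eight. Savin (2009) proved this for solutions that connect the two wells, and showed that energy minimisers are planar up to dimension seven. In the convolution model of phase transitions, the Laplacian is replaced by $J*u-u$ for a short-range kernel $J$. For this model such results have, to our knowledge, been available only in the plane.

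In this paper, we prove both of Savin's theorems for the convolution model with a smooth, radial, rapidly decaying kernel. We start from the observation of Budd and Van Gennip (2020) that Allen--Cahn dynamics and the Merriman--Bence--Osher (MBO) scheme are linked by one family of semi-discrete schemes. We regard a minimiser as a steady state of such a scheme, and the scheme as a continuum of MBO thresholdings. This gives a comparison principle and a calibration that need no regularity of the solution. The result therefore covers discontinuous fronts, the Ising--Kac mean field equation, the double-obstacle potential, and the MBO scheme itself, for which it is a Bernstein theorem.
\end{abstract}

\begin{keywords}\emph{De Giorgi conjecture, nonlocal Allen--Cahn equation, threshold dynamics, improvement of flatness, calibration.}\end{keywords}
\begin{subjclass}\emph{45G10, 35B53, 49Q05, 82B26}\end{subjclass}

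\section{Introduction}
In this paper, we will classify the entire minimisers of the energy
\begin{equation}\label{energy}
\frac14\iint J(x-y)\,|u(x)-u(y)|^2\,dx\,dy+\int W(u)\,dx,
\end{equation}
and the monotone solutions of its Euler--Lagrange equation
\begin{equation}\label{EL}
J*u-u=W'(u)\qquad\text{in }\R^n.
\end{equation}
Here $J$ is a probability density and $W$ is a double-well potential. The operator in \eqref{EL} has order zero and no scale invariance, and minimisers can be discontinuous.

Our point of view comes from Budd and Van Gennip \cite{BvG1,BvG2}. They showed, on graphs, that the MBO scheme is a special case of a semi-discrete scheme for Allen--Cahn flow. One step of that scheme is a diffusion followed by a pointwise minimisation, and its Lyapunov functional has the form \eqref{energy}. We use this link in the opposite direction, and study minimisers of \eqref{energy} as if they were steady states of the MBO scheme.

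\subsection{Contributions of this work}
The results below are the following.
\begin{itemize}
\item We prove that minimisers of \eqref{energy} are planar for $n\le7$, and that monotone steady states connecting the wells are planar for $n\le 8$ (Theorem \ref{main}).
\item In every dimension, we prove an improvement of flatness (Theorem \ref{improve}), and deduce that asymptotically flat minimisers are planar.
\item We obtain De Giorgi's conjecture, with Savin's limit assumption, for \eqref{EL} and for the Ising--Kac equation (Corollary \ref{classical}).
\item We obtain a Bernstein theorem for the Lyapunov functional of the MBO scheme (Corollary \ref{bernstein}).
\end{itemize}

The outline of the proof is Savin's: a blow-down, followed by an improvement of flatness obtained by compactness. The difference lies in the source of compactness. We do not prove a Harnack inequality. Instead, a calibration of the thresholds gives a $W^{1,1}$ bound on the height of the interface, and a single measure estimate turns convergence in $L^1$ into uniform convergence.

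\subsection{Background}
For the equation $\Delta u=W'(u)$, De Giorgi's conjecture was proved for $n=2$ by Ghoussoub and Gui \cite{GG}, and for $n=3$ by Ambrosio and Cabr\'e \cite{AC}. Savin \cite{Savin} proved it for $n\le8$ when $u$ tends to the wells at the ends of each vertical line, and Wang \cite{Wang} gave a second proof. It fails for $n\ge9$ \cite{dPKW}. For the fractional Laplacian, improvement of flatness is due to Savin \cite{Savin2} and to Dipierro, Serra and Valdinoci \cite{DSV}. Those works rely on the extension problem or on the heavy tails of the kernel.

The model \eqref{energy} arises from Ising systems with Kac potentials \cite{DOPT}. Its fronts, including discontinuous ones, were studied by Bates, Fife, Ren and Wang \cite{BFRW}, and its sharp interface limit by Alberti and Bellettini \cite{AB1,AB2}. The closest earlier result to ours is that of Hamel, Ros-Oton, Sire and Valdinoci \cite{HRSV}, who proved one-dimensional symmetry for compactly supported kernels when $n=2$; see also \cite{FG}. For the MBO scheme \cite{MBO}, the energy is the nonlocal perimeter of Esedo\=glu and Otto \cite{EO}. Flatness in the plane for a broad class of nonlocal perimeters is due to Cinti, Serra and Valdinoci \cite{CSV}.

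Several of our tools adapt known ones. That monotone solutions are minimisers goes back to \cite{AAC}, and nonlocal calibrations were built in \cite{Cabre,Pagliari,CEF}. The density estimate follows \cite{CC,SV}. Curved and lifted fronts are standard barriers \cite{KS,Chen}. Counting contact cubes in a nonlocal measure estimate comes from \cite{CS,Savin2}. The last step is the sliding method, as used in \cite{BHM}.

\subsection{Paper outline}
In section \ref{ground}, we fix our hypotheses, state the main theorem, and record the two results that we quote.

In section \ref{steady}, we show that minimisers are steady states of the semi-discrete scheme, and derive the calibration and a comparison principle.

In section \ref{large}, we prove density estimates and pass to the blow-down.

In section \ref{flat}, we prove the improvement of flatness.

Finally, in section \ref{proof} we prove the main theorem and draw its consequences.

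\section{Groundwork}\label{ground}
Let $n\ge2$. We write $x=(x',x_n)$, and $B_R$ and $B'_R$ for balls in $\R^n$ and $\R^{n-1}$, centred at the origin unless stated otherwise. The $L^2$ inner product is $\langle\cdot,\cdot\rangle$. A quantity is $\tiy$ if it is $O(R^{-p})$ for every $p$. The constants $c,C>0$ in estimates depend only on $n$, $J$ and $W$.

We assume that $J$ is a radial Schwartz function with $J\ge0$, $J(0)>0$ and $\int J=1$. We assume that $W\in C^2([-1,1])$ vanishes at $\pm1$ and is positive in between. Finally, we assume one of the following:
\begin{itemize}
\item[(S)] \emph{smooth wells}: $W'(\pm1)=0$ and $W''(\pm1)>0$;
\item[(O)] \emph{obstacle wells}: $W'(-1)>0>W'(1)$, and $J>0$ everywhere.
\end{itemize}
In both cases $W(a)\ge c(1-|a|)^2$. The functions $u,v,w$ are measurable with values in $[-1,1]$, and we write $U:=J*u$ and $V:=J*v$. These convolutions are smooth, with bounded derivatives.

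\begin{mydef}[Minimiser]
For $A\subseteq\R^n$, let $\cH(u;A)$ be \eqref{energy} with the first integral taken over pairs having at least one point in $A$, and the second over $A$. We call $u$ a \emph{minimiser} if $\cH(u;A)\le\cH(v;A)$ whenever $A$ is bounded and $v=u$ outside $A$.
\end{mydef}
Let $\Psi(a):=W(a)+\frac12a^2$. If $\psi:=v-u$ is supported in a bounded set $A$, then $\cH(v;A)-\cH(u;A)$ does not depend on $A$. We denote it by
\begin{equation}\label{diff}
\cH(v)-\cH(u)=\int\big(\Psi(v)-\Psi(u)-\psi\,U\big)\,dx-\frac12\langle\psi,J*\psi\rangle .
\end{equation}

\begin{mydef}[Semi-discrete scheme, cf. \cite{BvG2}]
For $s\in\R$, let
\[
g(s):=\argmin_{a\in[-1,1]}\ W(a)+\tfrac12|a-s|^2=\argmin_{a\in[-1,1]}\ \Psi(a)-as,
\]
and let $g^-(s)$ and $g^+(s)$ be the least and greatest elements of this set. The \emph{semi-discrete scheme} is $u_{j+1}\in g(J*u_j)$. We call $u$ a \emph{steady state} if $u(x)\in g(U(x))$ for all $x$.
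\end{mydef}
\begin{nb}
Let $J$ be a heat kernel and $W(a)=\frac\lambda2(1-a^2)$ with $0<\lambda\le1$. After rescaling $[0,1]$ to $[-1,1]$, this is the scheme of \cite{BvG1,BvG2} without the mass constraint, and $\cH$ is a multiple of its Lyapunov functional. For $\lambda=1$ it is the MBO scheme. In case \emph{(S)} with $W''\ge-1$, the steady states are the solutions of \eqref{EL}.
\end{nb}

We quote two results. For the first, extend $W$ by $|a|-1$ outside $[-1,1]$; truncation to $[-1,1]$ then lowers the energy. Let $\bar J(t):=\int J(z',t)\,dz'$ and $J_\varepsilon:=\varepsilon^{-n}J(\cdot/\varepsilon)$.

\begin{thm}[Alberti and Bellettini \cite{AB1,AB2}]\label{AB}
\emph{(i)} The energy \eqref{energy} on $\R$, with kernel $\bar J$, has a nondecreasing minimiser $q$ among functions with limits $\pm1$ at $\pm\infty$.

\emph{(ii)} For a ball $B\subset\R^n$, let
\[
F_\varepsilon(u;B):=\frac1{4\varepsilon}\int_B\int_BJ_\varepsilon(x-y)|u(x)-u(y)|^2+\frac1\varepsilon\int_BW(u).
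\]
As $\varepsilon\downarrow0$, sequences with bounded $F_\varepsilon$ are precompact in $L^1(B)$. The functionals $\Gamma$-converge in $L^1(B)$ to a positive multiple of $\Per(\{u=1\};B)$ for $u\in BV(B;\{\pm1\})$, and to $+\infty$ otherwise.
\end{thm}

\begin{thm}[Simons, De Giorgi; see \cite{Giusti}, Chapter 17, and \cite{Savin}]\label{Simons}
Let $E\subset\R^n$ minimise perimeter in every ball, and let $E$ and its complement have positive measure. Then $E$ is a half-space if $n\le7$, or if $n=8$ and $E-te_n\subseteq E$ for all $t>0$.
\end{thm}

We fix a right-continuous profile $q$ as in Theorem \ref{AB}, and set $Q:=\bar J*q$. We say that $v$ is \emph{monotone} if, for every $x'$, it is nonincreasing in $x_n$ and tends to $\mp1$ as $x_n\to\pm\infty$.

\begin{thm}\label{main}
Suppose that one of the following holds:
\begin{enumerate}
\item[\emph{(a)}] $n\le7$, and $u$ is a minimiser other than $\pm1$;
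\item[\emph{(b)}] $n\le8$, and $u$ is a monotone steady state;
\item[\emph{(c)}] $u$ is a minimiser, and for some $R_j\to\infty$ the functions $u(R_j\,\cdot)$ converge in $L^1_{loc}$ to a function equal to $1$ on a half-space and $-1$ on its complement.
\end{enumerate}
Then there are a unit vector $e$ and $t\in\R$ such that $u(x)=q(t-x\cdot e)$ a.e.
\end{thm}

Our hypotheses are preserved on replacing $u(x)$, $W(a)$ and $q(t)$ by $-u(x',-x_n)$, $W(-a)$ and $-q(-t)$. We call this \emph{reflection}, and choose all constants to suit both problems.

\section{Steady states and the link to the MBO scheme}\label{steady}
\subsection{The threshold map}
\begin{prop}\label{gprop}
\emph{(i)} The graph of $g$ is closed, and $g^+(s)\le g^-(s')$ for $s<s'$. Hence $g$ is single-valued outside a countable set. Also $g(s)=\{\pm1\}$ for $\pm s\ge1$.

\emph{(ii)} There are $b\in(0,\frac14)$ and $\mu\in(0,1)$ such that $g$ is single-valued and $\mu$-Lipschitz on each half-line $\{\pm s\ge1-2b\}$.

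\emph{(iii)} In case \emph{(S)}, if $|s|\le1$ and $a\in g(s)$ then $s=\Psi'(a)$. Hence the intervals $[g^-(s),g^+(s)]$, for $|s|\le1$, are disjoint.
\end{prop}
\begin{proof}
Closedness follows from the continuity of $\Psi$. If $a\in g(s)$ and $a'\in g(s')$, adding the two minimality inequalities gives $(a-a')(s-s')\ge0$. Clearly $g(\pm1)=\{\pm1\}$, and (i) follows.

In case (S) we have $\Psi'(\pm1)=\pm1$, so for $|s|<1$ neither endpoint is a minimiser. This gives (iii).

By closedness, $g(s)$ is near $1$ when $s$ is. In case (S) it solves $a+W'(a)=s$, and $W''\ge c$ near $1$. In case (O) it equals $1$, because $\Psi'(a)-s<0$ for $a$ and $s$ near $1$. With reflection, this gives (ii).
\end{proof}

\begin{prop}\label{minsteady}
A minimiser $u$ is a steady state, after a change on a null set. If $g(s)$ is not a singleton, then $\{U=s\}$ is null. Consequently, if $v$ is a steady state then $u\le v$ a.e. on $\{U\le V\}$.
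\end{prop}
\begin{proof}
Suppose that $u\notin g(U)$ on a set of positive measure. Then for some $a$ and $\epsilon>0$ we have $\Psi(a)-aU\le\Psi(u)-uU-\epsilon$ on a set of positive measure. Set $u$ equal to $a$ on a small bounded subset $A$ of it. By \eqref{diff} the energy changes by at most $-\epsilon|A|+C|A|^2<0$, a contradiction.

Next suppose that $g^-(s)<g^+(s)$ and that $\{U=s\}$ has positive measure. Then $u$ differs from one of $g^\pm(s)$ on a subset of positive measure, which we may take to have small diameter. Replace $u$ by that value on this subset. The integral in \eqref{diff} vanishes. The change $\psi$ has one sign and $J(0)>0$, so the last term is negative. This is again a contradiction. The final claim follows from Proposition \ref{gprop}(i).
\end{proof}

The first part of this proof applies to $q$, so $q\in g(Q)$ everywhere, by right-continuity and closedness. As $J$ is radial, each $q(t-x\cdot e)$ is a steady state, and its convolution with $J$ is $Q(t-x\cdot e)$.

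\begin{lem}\label{Qlem}
We have $Q'>0$. In case \emph{(S)}, $q$ is strictly increasing.
\end{lem}
\begin{proof}
We have $Q'=\bar J*dq$, which is positive in case (O). In case (S), if $Q'(t)=0$ then $q$ is constant near $t$, and hence so is $Q=\Psi'(q)$. So $\{Q'=0\}$ is open and closed, and therefore empty. The identity $Q=\Psi'(q)$ gives the second claim.
\end{proof}

\subsection{A calibration of the thresholds}
Let $\Psi^{**}$ be the convex envelope of $\Psi$ on $[-1,1]$, and let $\alpha(\ell)$ be its derivative, which exists for a.e. $\ell\in(-1,1)$. If $a\in g(s)$, then $\Psi(a)=\Psi^{**}(a)$ and $s$ is a subgradient of $\Psi^{**}$ at $a$. Therefore
\begin{equation}\label{thresh}
a>\ell\ \Rightarrow\ s\ge\alpha(\ell),\qquad a\le\ell\ \Rightarrow\ s\le\alpha(\ell).
\end{equation}
Thus one semi-discrete step is a continuum of MBO steps: the set $\{u_{j+1}>\ell\}$ is found by thresholding $J*u_j$ at $\alpha(\ell)$. We accordingly work with subgraphs in $\R^n\times(-1,1)$.

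\begin{thm}\label{calib}
Let $v$ be monotone. Suppose that $v\in g(P)$ everywhere, where $P$ is continuous and $|J*v-P|\le\kappa$. Define
\[
\Theta(x,\ell):=x_n-\sup\{t\mid v(x',t)>\ell\}.
\]
If $w\ge v$ and $w-v$ has bounded support, then
\[
\cH(w)-\cH(v)\ge\mathcal I(w)-\kappa\int(w-v),
\]
where
\[
\mathcal I(w):=\int_{\{\ell<w(x)\}}\int_{\{\ell'>w(y)\}}J(x-y)\,\mathbf 1_{\{\Theta(y,\ell')<\Theta(x,\ell)\}}\,dy\,d\ell'\,dx\,d\ell .
\]
\end{thm}
\begin{proof}
Write $\Theta=\Theta(x,\ell)$ and $\Theta'=\Theta(y,\ell')$. Up to null sets, $\{\Theta<t\}$ is the subgraph of $v(\cdot-te_n)$. The set $\{\Theta=\Theta'\}$ is null, since $\Theta'-y_n$ does not depend on $y_n$.

Let $D:=\{(x,\ell)\mid v(x)<\ell<w(x)\}$, so that $|D|=\int(w-v)$. We have $\Psi(w)\ge\Psi^{**}(w)$ and $\Psi(v)=\Psi^{**}(v)$. Hence \eqref{diff} and the symmetry of $J$ give
\[
\cH(w)-\cH(v)\ge\int_D\big(\alpha(\ell)-V(x)\big)-\int_D\int_DJ(x-y)\,\mathbf 1_{\{\Theta'<\Theta\}}.
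\]
By \eqref{thresh} and the continuity of $P$, we have $\alpha(\ell)=P(x-\Theta e_n)$. For a.e. $(x,\ell)\in D$ we have $\Theta>0$, and so
\[
\alpha(\ell)-V(x)\ge V(x-\Theta e_n)-V(x)-\kappa=\int_{\{0<\Theta'<\Theta\}}J(x-y)\,dy\,d\ell'-\kappa .
\]
Now $\{\Theta'>0\}\setminus D$ equals $\{\ell'>w(y)\}$ up to a null set. Subtracting therefore leaves the part of $\mathcal I(w)$ with $(x,\ell)\in D$. The remaining part vanishes, since there $\Theta<0<\Theta'$.
\end{proof}

\begin{cor}\label{monmin}
Monotone steady states are minimisers. In particular, so is each $q(t-x\cdot e)$.
\end{cor}
\begin{proof}
Taking $\kappa=0$ shows that increasing $v$ does not lower the energy. By reflection, neither does decreasing it. For a general perturbation $\psi=\psi_+-\psi_-$, \eqref{diff} shows that the change in energy is the sum of the changes due to $\psi_+$ and $-\psi_-$, plus $\langle\psi_+,J*\psi_-\rangle\ge0$.
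\end{proof}

\subsection{Comparison near the wells}
\begin{lem}\label{tail}
Let $u$ and $v$ be minimisers. Suppose that at each point of $B_{2R}(x)$ at least one of the following holds:
\begin{equation}\label{zone}
U\le V,\qquad V\ge1-b,\qquad U\le-1+b.
\end{equation}
Then $U-V\le\tiy$ on $B_R(x)$, and $u-v\le\tiy$ a.e. there. If \eqref{zone} holds on all of $\R^n$, then $U\le V$.
\end{lem}
\begin{proof}
Where $U>V$, both values lie in the same half-line of Proposition \ref{gprop}(ii). With Proposition \ref{minsteady}, this gives $u-v\le\mu(U-V)_+$ a.e. on $B_{2R}(x)$. Let $M(t)$ be the supremum of $(U-V)_+$ on $B_t(x)$. Convolving with $J$ gives
\[
M(t)\le\mu M(t+\sqrt R)+2\int_{|z|>\sqrt R}J\qquad\text{for }t+\sqrt R\le2R.
\]
Iterating $\lfloor\sqrt R\rfloor$ times from $t=R$ gives the first claims. Letting $R\to\infty$ gives the last.
\end{proof}
Fix $L>0$ with $Q(L)\ge1-b$ and $Q(-L)\le-1+b$. Comparing the planar front with the constants $\pm1$, we find that $q$ and $Q$ approach their limits at the rate $O(|t|^{-\infty})$.

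\section{Behaviour at large scales}\label{large}
\begin{lem}\label{density}
A minimiser satisfies $\cH(u;B_R)\le CR^{n-1}$ for $R\ge1$. Moreover, there is $R_0=R_0(n,J,W)$ such that
\[
U(x)\ge-1+b\ \Rightarrow\ \int_{B_R(x)}(1+u)^2\ge cR^n\qquad\text{for all }R\ge R_0 .
\]
\end{lem}
\begin{proof}
Let $u^\rho$ equal $-1$ in $B_\rho$ and $u$ outside. Comparison with $u^R$ gives the energy bound.

Next we prove an isoperimetric inequality. Let $w=-1$ outside a bounded set, and put $H:=\cH(w;\R^n)$ and $E:=\{w>0\}$. Since $|w-(2\cdot\mathbf 1_E-1)|^2\le CW(w)$, we have
\[
\int(1+w)^2\le C(H+|E|),\qquad\iint J(x-y)|\mathbf 1_E(x)-\mathbf 1_E(y)|\le CH.
\]
For an integer $N\ge1$, splitting a translation into $N$ equal steps gives $\|\mathbf 1_E-J_N*\mathbf 1_E\|_{L^1}\le CNH$. Also $\int_EJ_N*\mathbf 1_E\le\|J\|_\infty N^{-n}|E|^2$. This is at most $|E|/2$ for some $N\le C(1+|E|^{1/n})$, and then $|E|\le CNH$. Hence
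\begin{equation}\label{iso}
\int(1+w)^2\le C\big(H+H^{n/(n-1)}\big).
\end{equation}

Now take $x=0$, and let $\xi:=1+u$ and $A(R):=\int_{B_R}\xi^2$. As $J*\xi(0)\ge b$, we have $A(R_0)\ge c$ for a suitable $R_0\ge1$. Let $u_\rho$ equal $u$ in $B_\rho$ and $-1$ outside. Expanding the quadratic term,
\[
0\ge\cH(u)-\cH(u^\rho)=\cH(u_\rho;\R^n)-\int_{B_\rho}\int_{B_\rho^c}J(x-y)\xi(x)\xi(y).
\]
We apply \eqref{iso} to $u_\rho$ and integrate over $\rho\in(R,2R)$, for $R\ge R_0$. A pair $x,y$ is separated by $\partial B_\rho$ for a set of radii of length at most $|x-y|$. Therefore
\[
cR\,A(R)^{1-1/n}\le\int_{B_{2R}}\int_{\R^n}J(x-y)|x-y|\,\xi(x)\xi(y)\le CA(3R)+\tiy\le CA(3R).
\]
So $a_j:=A(3^jR_0)/(3^jR_0)^n$ satisfies $a_{j+1}\ge ca_j^{1-1/n}$. By induction $a_j\ge\min\{a_0,c^n\}$, which proves the claim.
\end{proof}

\begin{mydef}[Interface and flatness]
The \emph{interface} of $u$ is $\Sigma:=\{|U|\le1-b\}$. We call $u$ \emph{$(R,\theta)$-flat} in the direction $e$ if
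\[
U>1-b\ \text{ on }B_R\cap\{x\cdot e<-\theta\},\qquad U<-1+b\ \text{ on }B_R\cap\{x\cdot e>\theta\}.
\]
\end{mydef}

\begin{prop}\label{blow}
Under any hypothesis of Theorem \ref{main}, we may translate $u$ so that $0\in\Sigma$. Then for each $\epsilon>0$ there are arbitrarily large $R$ such that $u$ is $(R,\epsilon R)$-flat in some direction.
\end{prop}
\begin{proof}
By Corollary \ref{monmin}, $u$ is a minimiser in each case. If $\Sigma$ were empty, then $U>1-b$ everywhere or $U<-1+b$ everywhere, and Lemma \ref{tail} would give $u\equiv\pm1$. So we may suppose that $0\in\Sigma$.

Let $u_\varepsilon:=u(\cdot/\varepsilon)$. By the energy bound and Theorem \ref{AB}, along a sequence $\varepsilon\downarrow0$ we have $u_\varepsilon\to2\cdot\mathbf 1_E-1$ in $L^1_{loc}$. By Lemma \ref{density} and its reflection, $E$ and its complement have positive measure.

We check that $E$ minimises perimeter. Let $E'$ agree with $E$ outside a compact subset of $B_\rho$, let $\rho'>\rho$, and let $v_\varepsilon$ be a recovery sequence for $E'$ in $B_{\rho'}$. Compare $u_\varepsilon$ with the function equal to $v_\varepsilon$ in $B_t$ and to $u_\varepsilon$ outside, and average over $t\in(\rho,\rho')$. This gives
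\[
F_\varepsilon(u_\varepsilon;B_\rho)\le F_\varepsilon(v_\varepsilon;B_{\rho'})+\frac1{\rho'-\rho}\int|z|J(z)\int_{\substack{|x|<\rho'\\|x+\varepsilon z|>\rho}}|v_\varepsilon(x)-u_\varepsilon(x+\varepsilon z)|^2\,dx\,dz .
\]
The last term tends to zero by dominated convergence. So $\Per(E;B_\rho)\le\Per(E';B_{\rho'})$. Letting $\rho'\downarrow\rho$, for $\rho$ such that $\partial B_\rho$ carries no perimeter, shows that $E$ is minimising.

By Theorem \ref{Simons} in cases (a) and (b), and by assumption in case (c), we may take $E$ to be a half-space. By the density estimates its boundary contains $0$, so $E=\{x\cdot e<0\}$. Let $R=1/\varepsilon$. If $x\in B_R$ had $x\cdot e>\epsilon R$ and $U(x)\ge-1+b$, then Lemma \ref{density} on $B_{\epsilon R}(x)$ would contradict the $L^1$ convergence for large $R$. The other inequality follows by reflection.
\end{proof}

\section{Improvement of flatness}\label{flat}
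\begin{thm}\label{improve}
There are $\eta\in(0,1)$ and $\epsilon_0,\theta_0>0$ with the following property. Let $u$ be a minimiser with $0\in\Sigma$ which is $(R,\theta)$-flat, where $\theta_0\le\theta\le\epsilon_0R$. Then $u$ is $(\eta R,\eta\theta/2)$-flat in some direction.
\end{thm}
The constant $\eta$ depends only on $n$, and is chosen at the end of the section. We argue by contradiction. Suppose that there are counterexamples $u_k$, flat in the direction $e_n$, with $\theta_k\to\infty$ and $\theta_k/R_k\to0$. We mostly omit the index $k$, and all $o(\cdot)$ terms refer to $k\to\infty$. Let
\[
\kappa:=\theta/R^2.
\]
Then $\kappa\to0$ and $\tiy=o(\kappa)$. By Lemma \ref{tail}, a.e. on $B_{9R/10}$ we have
\begin{equation}\label{trap}
q(-\theta-L-x_n)-\tiy\le u\le q(\theta+L-x_n)+\tiy,
\end{equation}
and the same bounds hold with $U$ and $Q$ in place of $u$ and $q$.

Consider the compact sets
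\[
\mathcal S_k^\pm:=\big\{(x'/R,\,x_n/\theta)\ \big|\ |x'|\le R/2,\ |x_n|\le2\theta,\ \pm U(x)\ge-1+b\big\}.
\]
Passing to a subsequence, they converge in Hausdorff distance to sets $\mathcal S^\pm$. Define
\[
\overline f(y):=\max\{t\mid(y,t)\in\mathcal S^+\},\qquad\underline f(y):=\min\{t\mid(y,t)\in\mathcal S^-\}.
\]
These functions are upper and lower semicontinuous, respectively. Every vertical line in this region meets $\Sigma$, so $-1\le\underline f\le\overline f\le1$. Also $\underline f(0)\le0\le\overline f(0)$. We will show that $\overline f=\underline f$, and that this function is harmonic.

\subsection{Curved fronts}
Let $\varphi$ be a smooth function on $\R^{n-1}$ which is bounded along with each of its derivatives. The \emph{front of $\varphi$} is defined by
\[
\phi(x'):=\theta\varphi(x'/R),\quad\omega:=\sqrt{1+|\nabla\phi|^2},\quad d:=\frac{\phi-x_n}{\omega},\quad v:=q(d),\quad P:=Q(d).
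\]
Thus $v$ is monotone and $v\in g(P)$. With constants depending on $\varphi$, we have
\begin{equation}\label{sizes}
\begin{gathered}
\nabla\phi=O(\theta/R),\qquad\nabla^2\phi=\kappa\nabla^2\varphi(x'/R),\qquad\nabla^3\phi=o(\kappa),\\
\nabla\omega=o(\kappa),\qquad\nabla^2\omega=O(\kappa^2),\qquad\nabla^3\omega=O(\kappa^2).
\end{gathered}
\end{equation}
Since $\omega=1+O(\theta^2/R^2)$, we also have $d=\phi-x_n+o(\theta)$ on $B_R$.

\begin{lem}\label{front}
There is a positive continuous function $\Lambda$, independent of $\varphi$ and tending to $0$ at $\pm\infty$, such that uniformly on $\R^n$
\begin{equation}\label{resid}
J*v=P+\kappa\big(\Delta\varphi(x'/R)\,\Lambda(d)+o(1)\big).
\end{equation}
Moreover, for small $\delta>0$ and large $k$, the function $v^\delta:=g^+(P+\delta)\ge v$ satisfies
\begin{equation}\label{lift}
J*(v^\delta-v)\le\mu\delta+\frac{C_1\delta}{1+|d|},
\end{equation}
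where $C_1$ is independent of $\varphi$.
\end{lem}
\begin{proof}
We have $v=-1+\int\mathbf 1_{\{d>t\}}\,dq(t)$, and $\{d>t\}$ is the subgraph of $\phi_t:=\phi-t\omega$. The range $|t|>\kappa^{-1/2}$ has $dq$-measure $o(\kappa)$, so let $|t|\le\kappa^{-1/2}$. By \eqref{sizes},
\[
\nabla\phi_t=\nabla\phi+|t|\,o(\kappa),\qquad\nabla^2\phi_t=\nabla^2\phi+o(\kappa),\qquad\nabla^3\phi_t=o(\kappa).
\]
Fix $x$, and put $a:=\phi_t(x')-x_n=\omega(d-t)$ and $p:=\nabla\phi_t(x')$. Let $\mathcal J(s):=\int_{-\infty}^s\bar J$. We expand $\phi_t(x'+z')$ in $z'$. Using the radial symmetry of $J$ to evaluate the half-space term, we get
\begin{align*}
J*\mathbf 1_{\{d>t\}}(x)&=\int\int_{-\infty}^{\phi_t(x'+z')-x_n}J(z',z_n)\,dz_n\,dz'\\
&=\mathcal J\Big(\frac a{\sqrt{1+|p|^2}}\Big)+\frac12\int J(z',a+p\cdot z')\ z'\cdot\nabla^2\phi(x')z'\,dz'+o(\kappa).
\end{align*}
Here $p=o(1)$, $\omega=1+o(1)$ and $a/\sqrt{1+|p|^2}=(d-t)(1+|t|\,o(\kappa))$. As $J$ is a Schwartz function, the right side equals
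\[
\mathcal J(d-t)+\kappa\,\Delta\varphi\,\Lambda_0(d-t)+(1+|t|)\,o(\kappa),\qquad\Lambda_0(s):=\frac12\int J(z',s)z_1^2\,dz'.
\]
Integrating against $dq$, which has a finite first moment, gives \eqref{resid} with $\Lambda:=\Lambda_0*dq$. The function $\Lambda_0$ is positive exactly where $\bar J$ is. So $\Lambda>0$ by Lemma \ref{Qlem}.

For \eqref{lift}, Proposition \ref{gprop}(ii) gives $g^+(Q(t)+\delta)\le q(t)+\mu\delta$ for $|t|\ge L$. For $|t|\le L$, Lemma \ref{Qlem} gives $Q(t)+\delta<Q(t+C\delta)$, so $g^+(Q(t)+\delta)\le q(t+C\delta)$. Hence $v^\delta-v\le\mu\delta+\zeta(d)$, where
\[
\zeta(t):=\big(q(t+C\delta)-q(t)\big)\mathbf 1_{\{|t|\le L\}},\qquad\int\zeta\le C\delta .
\]
For large $k$ we have $|\nabla\phi|\le1$. Then $|d(y)|\le L$ implies $|d(x)|\le C(1+|x-y|)$, and so
\[
J(x-y)\le C(1+|x'-y'|)^{-n}(1+|d(x)|)^{-1}.
\]
Integrating $J(x-y)\zeta(d(y))$ first in $y_n$ and then in $y'$ gives \eqref{lift}.
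\end{proof}

\subsection{Contact points}
\begin{lem}\label{contact}
Let $\overline{B'_\rho}(y_0)\subset B'_{1/4}$. Suppose that $\varphi(y_0)<\overline f(y_0)$, and that $\varphi>\overline f$ on the annulus $\{3\rho/4\le|y-y_0|\le\rho\}$. Let $\beta>0$ and $\delta:=\beta\kappa$. For large $k$ there is $t\ge0$ such that the front of $\varphi+t$ satisfies
\[
U\le P+\delta\quad\text{on }\mathcal Z:=R\,\overline{B'_\rho}(y_0)\times[-R/2,R/2],
\]
with equality at a point $x^*$ lying over $R\,B'_{3\rho/4}(y_0)$. At $x^*$ we have
\begin{equation}\label{contactineq}
J*|v^\delta-u|\le\kappa\Big(\Delta\varphi\,\Lambda(d)-(1-\mu)\beta+\frac{C_1\beta}{1+|d|}+o(1)\Big).
\end{equation}
\end{lem}
\begin{proof}
Let $M(t)$ be the maximum of $U-P$ over $\mathcal Z$. It is continuous in $t$. Some points of $\mathcal S_k^+$ converge to $(y_0,\overline f(y_0))$. At these points $U\ge-1+b$, while $d\to-\infty$ for $t=0$. So $M(0)\ge b/2$ for large $k$. For a large fixed $t_1$, \eqref{trap} gives $M(t_1)\le\tiy$. Hence $M(t)=\delta$ for some $t\in(0,t_1)$. Let $x^*$ attain this maximum.

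Where $|x_n|\ge R/4$, \eqref{trap} gives $U-P\le\tiy$. Next, each point of the annulus is the centre of a small closed ball on which $\overline f<a<\varphi$ for some constant $a$. For large $k$ we have $U<-1+b$ over the dilate of this ball by $R$, at heights between $a\theta$ and $3R/4$. Lemma \ref{tail} then gives
\[
U\le Q(a\theta+L-x_n)+\tiy\le P+\tiy
\]
on the part of $\mathcal Z$ over the concentric ball of half the radius. Finitely many such balls cover the annulus. So $x^*$ does not lie over the annulus, and it is at distance at least $\rho R/4$ from $\partial\mathcal Z$.

On $\mathcal Z$ we have $u\le g^+(U)\le v^\delta$. So at $x^*$, where $U=P+\delta$,
\[
J*|v^\delta-u|=J*v^\delta-U+\tiy=(J*v-P)+J*(v^\delta-v)-\delta+\tiy.
\]
Lemma \ref{front} now gives \eqref{contactineq}.
\end{proof}
\begin{nb}
These proofs are uniform over any family of functions $\varphi$ that is bounded in $C^4$ and satisfies the two strict inequalities with a common margin.
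\end{nb}

\begin{cor}\label{subh}
On $B'_{1/4}$, $\overline f$ is subharmonic and $\underline f$ is superharmonic.
\end{cor}
\begin{proof}
For upper semicontinuous functions, being subharmonic is equivalent to being a viscosity subsolution. Suppose that $\overline f$ is not one. Then there are $\varphi$ and a ball as in Lemma \ref{contact}, with $\Delta\varphi\le-a<0$ on the ball. Choose $L'$ with $C_1/(1+L')\le(1-\mu)/2$, and then $\beta$ with $C_1\beta<a\min_{[-L',L']}\Lambda$. For large $k$, the right side of \eqref{contactineq} is negative both when $|d|\le L'$ and when $|d|>L'$. This is impossible. The claim for $\underline f$ follows by reflection.
\end{proof}

\subsection{The height function}
We first fix some constants. Choose $L_1$ such that
\begin{equation}\label{L1}
(n-1)\Lambda(t)+\frac{C_1}{1+|t|}\le\frac{1-\mu}2\qquad\text{for }|t|\ge L_1 .
\end{equation}
Let $K$ be a smooth radial probability density, positive in a ball $B_r$ and zero outside it. Let $\bar K$ be its one-dimensional marginal. We choose $r$ so that
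\begin{equation}\label{rchoice}
J>0\text{ on }\overline{B_{2r}},\qquad(\bar K*q)'>0\text{ on }[-L_1-1,L_1+1].
\end{equation}
In case (S) any small $r$ works, by Lemma \ref{Qlem}. In case (O) any large $r$ works. On that interval we then have $|\bar K*q|\le1-2c_0$ for some $c_0>0$.

Let $Z:=B'_{R/4}\times(-2\theta,2\theta)$. We measure the local distance to horizontal fronts by
\[
m[u](x):=\inf_{t\in\R}\int_{B_r(x)}|u(y)-q(t-y_n)|\,dy .
\]

\begin{lem}\label{cacc}
We have $\int_Zm[u]^2\le C\theta^2R^{n-3}$.
\end{lem}
\begin{proof}
Fix $\varphi$ with values in $[-3,2]$, equal to $-3$ on $B'_{1/3}$ and to $2$ outside $B'_{2/5}$. Let $v$ be its front. Set
\[
Z_1:=B'_{R/2}\times(-R/2,R/2),\qquad\psi:=(u-v)_+\mathbf 1_{Z_1},\qquad w:=v+\psi .
\]
By \eqref{trap} and the decay of $q$, we have $\int\psi\le C\theta R^{n-1}$, and $\psi=\tiy$ within distance $R/10$ of $\partial Z_1$.

At each point, $w$ and $u-\psi$ are $u$ and $v$ in some order. So the $\Psi$ terms in \eqref{diff} cancel in the sum
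\[
\big(\cH(w)-\cH(v)\big)+\big(\cH(u-\psi)-\cH(u)\big)=\langle\psi,J*(u-v-\psi)\rangle .
\]
As $u-v-\psi\le0$ on $Z_1$, the right side is at most $\tiy$. The second bracket is nonnegative by minimality. By \eqref{resid} we have $|J*v-P|\le C\kappa$, so Theorem \ref{calib} gives
\begin{equation}\label{Ibound}
\mathcal I(w)\le C\kappa\,\theta R^{n-1}+\tiy\le C\theta^2R^{n-3}.
\end{equation}

Let $x\in Z$. On $B_r(x)$ we have $v=q(-3\theta-y_n)$, so $w=u+\tiy$ there by \eqref{trap}. Over this ball, the sublevel sets of $\Theta$ are the subgraphs of the functions $q_t:=q(t-y_n)$. Unless $w\equiv\pm1$ on the ball, in which case $m[w](x)=0$, we can choose $t$ so that
\[
\int_{B_r(x)}(w-q_t)_+=\int_{B_r(x)}(q_t-w)_+\ge\tfrac12m[w](x).
\]
Almost every pair made of a point of $\{q_t<\ell<w\}$ and a point of $\{w<\ell'<q_t\}$ is counted in $\mathcal I(w)$. By \eqref{rchoice}, its weight is at least $c$. Hence $m[w](x)^2$ is at most $C$ times the part of $\mathcal I(w)$ coming from $B_r(x)\times B_r(x)$. We integrate over $x\in Z$ and use \eqref{Ibound}.
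\end{proof}

Let $\tilde u:=K*u$. Let $\gamma$ be the continuous function equal to $0$ on $[-1,-1+c_0/2]$, equal to $1$ on $[1-c_0/2,1]$, and affine in between. For $y\in B'_{1/4}$, define the \emph{height function}
\[
f_k(y):=\frac1\theta\int_{-2\theta}^{2\theta}\gamma\big(\tilde u(Ry,t)\big)\,dt-2 .
\]

\begin{cor}\label{height}
Along a subsequence, $f_k$ converges a.e. on $B'_{1/4}$ to a function $f$. Moreover, for all $y$ outside a set of measure $o(1)$, and all $|t|<2\theta$,
\begin{equation}\label{column}
|\tilde u(Ry,t)|\le1-c_0\ \Rightarrow\ |f_k(y)-t/\theta|\le\theta^{-1/2}.
\end{equation}
\end{cor}
\begin{proof}
Let $T:=Z\cap\{|\tilde u|<1-c_0/2\}$. If $x\in T$, then
\[
\int_{B_r(x)}W(u)+\int_{B_r(x)}\int_{B_r(x)}|u(y)-u(z)|^2\ge c,
\]
since otherwise $u$ would be close to $1$ or to $-1$ in $L^2(B_r(x))$. By \eqref{rchoice} and the energy bound, it follows that $|T|\le CR^{n-1}$.

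The function $K*q_t$ is independent of $x'$ and nonincreasing in $x_n$. So $|\nabla'\tilde u|+(\partial_n\tilde u)_+\le Cm[u]$. By the Cauchy--Schwarz inequality and Lemma \ref{cacc},
\begin{equation}\label{BV}
\int_Z|\nabla'\gamma(\tilde u)|+\big(\partial_n\gamma(\tilde u)\big)_+\le C\int_Tm[u]\le C\theta R^{n-2}.
\end{equation}
Thus $f_k$ is bounded in $W^{1,1}(B'_{1/4})$, which gives the first claim.

Call $y$ good if the vertical segment of $Z$ over $Ry$ meets $T$ in length at most $\sqrt\theta$, and the upward variation of $\gamma(\tilde u)$ along it is less than $c_0/4$. By \eqref{BV} and the bound on $|T|$, the other $y$ have measure at most $C(\theta^{-1/2}+\theta/R)=o(1)$.

Let $y$ be good and $|\tilde u(Ry,t)|\le1-c_0$. At that point $c_0/4\le\gamma(\tilde u)\le1-c_0/4$. So $\gamma(\tilde u)>0$ below it, and $\gamma(\tilde u)<1$ above it. Outside $T$, it therefore equals $1$ below and $0$ above. This gives \eqref{column}.
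\end{proof}

\subsection{A measure estimate}
It remains to exclude thin spikes of the interface, which $\overline f$ would see but $f$ would not.

\begin{lem}\label{abp}
Almost everywhere on $B'_{1/4}$, we have $\overline f\le f\le\underline f$.
\end{lem}
\begin{proof}
By reflection it suffices to prove the first inequality. Let $y_0$ be a Lebesgue point of $f$ and let $\sigma\in(0,1)$. Take $\rho$ so small that $\overline f\le\overline f(y_0)+\sigma$ on $\overline{B'_\rho}(y_0)\subset B'_{1/4}$. For $p\in B'_{\rho/8}(y_0)$, let
\[
\varphi_p(y):=\overline f(y_0)-\frac\sigma8+\frac A2|y-p|^2,\qquad A:=\frac{8\sigma}{\rho^2},
\]
cut off outside $B'_1$. Then $\varphi_p(y_0)\le\overline f(y_0)-\sigma/16$, and $\varphi_p\ge\overline f(y_0)+\frac{23}{16}\sigma$ on the annulus. So Lemma \ref{contact} applies uniformly in $p$. We take $\beta=A$, and obtain for each $p$ a front and a contact point $x^*$.

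Below, $k$ is large in terms of $\rho$ and $\sigma$, but the constants do not depend on them. Since $\Delta\varphi_p=(n-1)A$, \eqref{contactineq}, \eqref{L1} and \eqref{lift} give
\begin{equation}\label{close}
|d(x^*)|\le L_1,\qquad J*|u-v|(x^*)\le CA\kappa .
\end{equation}
The first bound, together with \eqref{trap} for $U$, gives
\begin{equation}\label{hbound}
\big(\overline f(y_0)-\sigma/8\big)\theta-C\le x_n^*\le\theta+C .
\end{equation}

Tile $\R^n$ by a lattice of cubes of diameter $\min\{r,\frac12\}$. Call a cube a \emph{contact cube} if it contains $x^*$ for some $p$. Let $x$ be any point of that cube. By \eqref{rchoice} and \eqref{close},
\[
|\tilde u-K*v|(x)+|\nabla\tilde u-\nabla(K*v)|(x)\le CA\kappa .
\]
We have $|d(x)|\le L_1+1$, and $d(x+z)-d(x)\to-z_n$ uniformly for $|z|\le r$. So $K*v$ and $-\partial_n(K*v)$ at $x$ are within $o(1)$ of $\bar K*q$ and $(\bar K*q)'$ at $d(x)$. Hence
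\begin{equation}\label{incube}
|\tilde u(x)|\le1-c_0,\qquad-\partial_n\tilde u(x)\ge c .
\end{equation}
As measures, $\nabla'v=(\nabla\phi-d\,\nabla\omega)(-\partial_nv)$, and $-\partial_nv\ge0$. On $B_r(x)$, \eqref{sizes} gives $\nabla\phi-d\,\nabla\omega=A\kappa(x'-Rp)+O(A\kappa)$. Convolving with $K$, we conclude that
\[
-\frac{\nabla'\tilde u(x)}{\partial_n\tilde u(x)}=A\kappa(x'-Rp)+O(A\kappa).
\]
The left side does not depend on $p$. So all the $p$ whose contact point lies in a given cube belong to one ball of radius $C/R$. There are therefore at least $c(\rho R)^{n-1}$ contact cubes.

Next, suppose that the contact points $x^1$ and $x^2$ of two fronts lie in the same vertical column of cubes. Then $P_2(x^1)\ge U(x^1)-\delta=P_1(x^1)$, so $d_2(x^1)\ge-L_1$. Also $d_2(x^2)\le L_1$, and so $x^1_n\le x^2_n+C$. By symmetry $|x^1_n-x^2_n|\le C$. Thus each column holds at most $C$ contact cubes, and their projection to $\R^{n-1}$ has measure at least $c(\rho R)^{n-1}$.

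By \eqref{hbound}, \eqref{incube} and \eqref{column}, we have $f_k\ge\overline f(y_0)-\sigma/4$ on a subset of $B'_\rho(y_0)$ of measure at least $c\rho^{n-1}-o(1)$. Letting $k\to\infty$,
\[
\big|\{y\in B'_\rho(y_0)\mid f(y)\ge\overline f(y_0)-\sigma/4\}\big|\ge c\rho^{n-1}.
\]
This holds for all small $\rho$, so $f(y_0)\ge\overline f(y_0)-\sigma/4$. Finally, $\sigma$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{improve}]
The function $\overline f-\underline f$ is nonnegative. It is subharmonic by Corollary \ref{subh}, and zero a.e. by Lemma \ref{abp}. By the mean value inequality it vanishes identically on $B'_{1/4}$. So $h:=\overline f=\underline f$ is harmonic there, with $|h|\le1$ and $h(0)=0$. Hence there is $\eta\in(0,\frac18)$, depending only on $n$, such that
\[
|h(y)-\nabla h(0)\cdot y|\le\eta/4\qquad\text{for }|y|\le\eta .
\]
Let $e$ be the unit vector along $(-\theta\nabla h(0)/R,\,1)$. By assumption, $u$ is not $(\eta R,\eta\theta/2)$-flat in the direction $e$. After reflecting and passing to a subsequence, there are points $x\in B_{\eta R}$ with $x\cdot e>\eta\theta/2$ and $U(x)\ge-1+b$. They satisfy
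\[
\nabla h(0)\cdot x'/R+\eta/2<x_n/\theta\le1 .
\]
In the limit we obtain $(y,t)\in\mathcal S^+$ with $|y|\le\eta$ and $t\ge\nabla h(0)\cdot y+\eta/2>\overline f(y)$. This contradicts the definition of $\overline f$.
\end{proof}

\section{Proof of the main theorem}\label{proof}
\subsection{Interfaces in a slab}
\begin{lem}\label{slab}
Let $u$ be a minimiser with $U>1-b$ for $x_n<-\theta_0$ and $U<-1+b$ for $x_n>\theta_0$. Then $u(x)=q(t-x_n)$ a.e., for some $t\in\R$.
\end{lem}
\begin{proof}
We first note a strong comparison principle. Let $u_1\le u_2$ satisfy $g^-(U_i)\le u_i\le g^+(U_i)$ a.e., where $U_i:=J*u_i$. Suppose that $U_1(x)=U_2(x)$ at some point $x$. Then $u_1=u_2$ a.e. on $\{J(x-\cdot)>0\}$. In case (O) this set is $\R^n$. In case (S) it contains a ball about $x$, and on that ball $U_1=U_2$ by Proposition \ref{gprop}(iii). So $\{U_1=U_2\}$ is open and closed. In both cases $u_1=u_2$ a.e.

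Fix a unit vector $e$ with $e\cdot e_n>0$, and let $U^t:=U(\cdot+te)$. For large $t$, the pair $U^t,U$ satisfies \eqref{zone} everywhere, so $U^t\le U$ by Lemma \ref{tail}. Let $t^*\ge0$ be the least number such that $U^t\le U$ for all $t\ge t^*$. Suppose that $t^*>0$, and let $S:=\{|x_n|\le\theta_0+t^*\}$.

If $\inf_S(U-U^{t^*})>0$, then $U^t\le U$ on $S$ for $t$ slightly below $t^*$, because $U$ is Lipschitz. Outside $S$, one of the other two conditions in \eqref{zone} holds. So $U^t\le U$ everywhere, contradicting the choice of $t^*$.

Hence $(U-U^{t^*})(x^j)\to0$ for some points $x^j\in S$. Translate $u$ horizontally by $(x^j)'$. Along a subsequence, the translates converge weakly* to some $u_\infty$, and their convolutions with $J$ converge locally uniformly to $U_\infty=J*u_\infty$. As the graph of $g$ is closed, $g^-(U_\infty)\le u_\infty\le g^+(U_\infty)$ a.e. By Proposition \ref{minsteady} we also have $u_\infty(\cdot+t^*e)\le u_\infty$, and the convolutions of these two functions agree at a point. By strong comparison, $U_\infty$ is periodic in the direction $e$. This is impossible, since $U_\infty\ge1-b$ for $x_n<-\theta_0$ and $U_\infty\le-1+b$ for $x_n>\theta_0$.

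So $t^*=0$. Thus $e\cdot\nabla U\le0$ whenever $e\cdot e_n>0$, and so $U$ depends only on $x_n$. By Lemma \ref{tail}, $U\le Q(t-x_n)$ for large $t$, and there is a least such $t$. For this $t$ the two functions agree at some point, since otherwise Lemma \ref{tail} would allow us to lower $t$ as above. Strong comparison gives $u=q(t-x_n)$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{blow} we may suppose that $0\in\Sigma$, and that $u$ is $(R,\epsilon_0R)$-flat for some arbitrarily large $R$. For such an $R$, let $i$ be the least integer with $(\eta/2)^i\epsilon_0R<\theta_0$. Applying Theorem \ref{improve} $i$ times shows that $u$ is $(\eta^iR,\theta_0)$-flat in some direction $e_R$. As $i$ is least,
\[
\eta^iR\ge2^{i-1}\eta\theta_0/\epsilon_0 .
\]
This tends to infinity with $R$, because $i$ does. Let $e$ be a limit point of the $e_R$. Then $U>1-b$ on $\{x\cdot e<-\theta_0\}$ and $U<-1+b$ on $\{x\cdot e>\theta_0\}$. After a rotation, Lemma \ref{slab} completes the proof.
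\end{proof}

\subsection{Consequences of Theorem \ref{main}}
\begin{cor}\label{classical}
Assume \emph{(S)} and $n\le8$. Every continuous monotone solution of \eqref{EL} is planar. In particular, let $\beta>1$, and let $m_\beta>0$ solve $m_\beta=\tanh(\beta m_\beta)$. Then every solution of $m=\tanh(\beta J*m)$ that decreases from $m_\beta$ to $-m_\beta$ along each vertical line is planar.
\end{cor}
\begin{proof}
Along a vertical line, $u$ takes every value in $(-1,1)$, and $\Psi'(u)=U$ is nonincreasing. So $\Psi$ is convex, and $u$ is a steady state. Theorem \ref{main}(b) applies. For the second claim, $u:=m/m_\beta$ solves \eqref{EL} for the even potential with $W(\pm1)=0$ and
\[
W'(a)=(\beta m_\beta)^{-1}\operatorname{artanh}(m_\beta a)-a,
\]
which satisfies (S).
\end{proof}

\begin{cor}\label{bernstein}
Let $J>0$, for instance the heat kernel of the MBO scheme, and let $n\le7$. Suppose that $E\subseteq\R^n$ minimises $\int_E\int_{E^c}J(x-y)$ under bounded perturbations. Then, up to a null set, $E$ is empty, all of $\R^n$, or a half-space.
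\end{cor}
\begin{proof}
Take $W(a)=\frac12(1-a^2)$ and $u:=2\cdot\mathbf 1_E-1$. If $v=u$ outside a bounded set $A$, then
\[
\cH(v;A)=\frac12\iint J(x-y)\big(1-v(x)v(y)\big)\ge\frac12\iint J(x-y)|v(x)-v(y)|,
\]
where the integrals are over pairs having a point in $A$. Equality holds for $v=u$. The right side is the average over $\ell\in(-1,1)$ of its values at the functions $2\cdot\mathbf 1_{\{v>\ell\}}-1$. Each of these corresponds to a bounded perturbation of $E$. So $u$ is a minimiser, and Theorem \ref{main}(a) applies.
\end{proof}

\section{Conclusion}
We have treated the convolution model of phase transitions as a threshold scheme, using the link of \cite{BvG1,BvG2}. This let us prove that its minimisers are planar up to dimension seven, and that its monotone fronts are planar up to dimension eight. One argument covers smooth fronts, discontinuous fronts and the MBO scheme. The dimension is restricted only through the Bernstein theorem for perimeter.

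Some questions remain. As in Savin's theorem, our monotone solutions are assumed to tend to the wells, and we have not removed this assumption. We expect the dimensions seven and eight to be sharp, but we have not constructed counterexamples. Finally, our kernels are smooth and radial, and in the obstacle case they are positive. It would be interesting to treat rough and anisotropic kernels, and the mass-constrained minimisers that correspond to the scheme of \cite{BvG2}.

\end{document}
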